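\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.6cm]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{conjecture}[theorem]{Conjecture}
\numberwithin{equation}{section}

\def\o{\omega}
\def\ddb{i\partial\bar\partial}
\def\vep{\varepsilon}
\def\Hc{\mathcal H_\o}
\def\Kc{\mathcal K}
\def\Wc{\mathcal W}
\def\Qc{\mathcal Q}
\def\Sc{\mathcal S}
\def\Jc{\mathcal J}
\def\PP{\mathbb P}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Ca}{Ca}
\DeclareMathOperator{\Ent}{Ent}
\DeclareMathOperator{\re}{Re}

\title{Algebraic limits of K\"ahler metrics with bounded scalar curvature and the minimization of the Calabi energy}
\author{Claude}
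\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Consider a sequence of polarized K\"ahler manifolds whose volumes are bounded and whose scalar curvatures are bounded in $L^p$, with $p$ large. First, we show that if the sequence does not collapse in one holomorphic chart, then a subsequence converges on a Zariski open subset of a projective variety. No bound on the Ricci curvature, the Sobolev constant, the diameter or the entropy is assumed, and the complex structure may vary. Consequently the manifolds split into algebraic pieces, on which the metrics converge, and a part that collapses. Second, on every polarized manifold we construct a minimizing sequence for the Calabi energy to which this applies, and all of whose pieces are extremal. The sequence follows the weak Calabi flow up to a sublinear error. This establishes, in all dimensions and without symmetry, a weak form of Donaldson's conjectural picture for manifolds with no canonical metric.
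\end{abstract}

\section{Introduction}

Let $X$ be a connected projective manifold of dimension $n$ with an ample line bundle $L$, and let $\o\in 2\pi c_1(L)$ be a K\"ahler form of volume $V=\int_X\o^n$. On the space $\Hc$ of smooth functions $u$ with $\o_u=\o+\ddb u>0$, the Calabi energy is
$$\Ca(u)=V^{-1}\int_X(S_{\o_u}-\bar S)^2\,\o_u^n,$$
where $S$ is the scalar curvature and $\bar S$ is its mean. The critical points of $\Ca$ are the extremal metrics, for which $\nabla^{1,0}S$ is holomorphic. They include the constant scalar curvature K\"ahler (csc-K) metrics. The Calabi energy is the squared length of the gradient of the K-energy $\Kc$, whose downward gradient flow is the Calabi flow.

Following Streets \cite{st}, Berman, Darvas and Lu \cite{bdl} studied this flow in the completion $(\mathcal E^2,d_2)$ of $\Hc$. They proved that a trajectory either $d_1$-converges to a minimizer of $\Kc$ or leaves every bounded set. In the first case the limit is a csc-K metric \cite{bdl2,cc2}. In the second case much is now known about potentials and numerical invariants. There is an optimal destabilizing geodesic ray \cite{xia,zh}, and $\inf\Ca$ is computed by test configurations, as conjectured in \cite{do3} and proved in \cite{hi} (see also \cite{lw}). These results do not say what happens to the metrics. The expected answer goes back to Donaldson, and we state it loosely.

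\begin{conjecture}\label{conj}\textup{\cite{do1,do2}} As the Calabi energy decreases to its infimum, the manifold breaks up. On some parts, which are open subsets of algebraic varieties, the metrics converge to extremal metrics. The remainder collapses.
\end{conjecture}

Sz\'ekelyhidi \cite{sz2} verified this for symmetric metrics on a ruled surface, where both breaking and collapse occur, and he studied the corresponding decomposition of toric polytopes in \cite{sz1}. Further examples and questions are in \cite{tz}. Since the smooth Calabi flow can become singular in finite time \cite{oai}, we work with minimizing sequences.

\paragraph{Limits under a scalar curvature bound.}
The main obstacle is the lack of a compactness theory. Donaldson and Sun \cite{ds} proved that limits of polarized manifolds are algebraic, assuming non-collapsing and a bound on the Ricci curvature. A lower Ricci bound suffices \cite{ls}. For related results on extremal metrics with a Sobolev bound and on non-collapsed csc-K surfaces see \cite{cw,zz}. The estimates of Chen and Cheng \cite{cc1,cc2} need only the scalar curvature, but they require a bound on the entropy, which fails along a diverging sequence.

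Throughout the paper we fix a real number $p\geq 5n^2$. Let $(X_j,L_j)$ be connected polarized $n$-folds with K\"ahler forms $\o_j\in2\pi c_1(L_j)$. We call this sequence \emph{admissible} if
\begin{equation}\label{adm}
\sup_j\int_{X_j}\big(1+|S_{\o_j}|^p\big)\,\o_j^n<\infty .
\end{equation}
For instance, any sequence of csc-K manifolds with fixed Hilbert polynomial is admissible. We write $\vol$ for the measure $\o_j^n$.

\begin{definition}
Let $Y$ be a connected complex $n$-manifold. A \emph{chart} modelled on $Y$ is a sequence of holomorphic embeddings $f_j:Y_j\to X_j$ with the following properties. The sets $Y_j\subset Y$ are open and contain any given compact set for large $j$. Near each point of $Y$ the forms $f_j^*\o_j$ have potentials that are bounded uniformly for large $j$. The chart is \emph{non-collapsed} if $\liminf\vol(f_j(K))>0$ for some compact $K\subset Y$.

A \emph{piece} is a chart $\iota_j$ modelled on a smooth affine variety $M$ such that $\iota_j^*\o_j$ converges, in $C^{1}_{loc}$ and weakly in $W^{2,p}_{loc}$, to a K\"ahler metric $\o_M$ which extends as a closed positive current to a smooth projective compactification of $M$.
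\end{definition}

A chart is not required to satisfy any pointwise bound on the metric. An almost Euclidean ball of fixed radius with a lower Ricci bound contains a non-collapsed chart \cite{ls}. In particular so does a ball of bounded geometry. Our first result says that one such chart forces convergence on a whole algebraic variety.

\begin{theorem}[Theorem \ref{thm:piece}]\label{thmA}
Suppose an admissible sequence has a non-collapsed chart $f_j$. Then a subsequence has a piece $(M,\iota_j)$ that absorbs the chart: for every compact $K\subset Y$ and $\vep>0$ there is a compact $K'\subset M$ with $\vol(f_j(K)\setminus\iota_j(K'))<\vep$ for large $j$. If the $\o_j$ are csc-K, the convergence on $M$ is smooth.
\end{theorem}

Repeated application gives a thick-thin decomposition.

\begin{theorem}[Theorem \ref{thm:decomp}]\label{thmB}
Every admissible sequence has a subsequence with at most countably many pieces $(M_a,\iota^a_j)$ such that:
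\begin{itemize}
\item[(i)] For each $j$, the images of the $\iota_j^a$ are disjoint and only finitely many are non-empty. Their union $X_j^{\rm thick}$ satisfies $\vol(X_j^{\rm thick})\to\sum_a\int_{M_a}\o_{M_a}^n$.
\item[(ii)] The complement collapses: $\vol(f_j(K)\setminus X_j^{\rm thick})\to0$ for every chart $f_j$ and every compact $K$.
\end{itemize}
\end{theorem}

\paragraph{Minimizing the Calabi energy.}
The Calabi energy controls the scalar curvature only in $L^2$, so a general minimizing sequence is not admissible. We construct one that is.

\begin{theorem}[Theorem \ref{thm:min}]\label{thmC}
Let $(X,L)$ be any polarized manifold. There are $u_j\in\Hc$ and $\tau_j\to\infty$ such that:
\begin{itemize}
\item[(i)] $\Ca(u_j)\to\inf_{\Hc}\Ca$, and the sequence $(X,L,\o_{u_j})$ is admissible.
\item[(ii)] Every piece of every subsequence is a smooth extremal K\"ahler manifold with bounded scalar curvature. If $\inf\Ca=0$, its scalar curvature is the constant $\bar S$.
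\item[(iii)] $d_2(u_j,c_{\tau_j})=o(\tau_j)$ for every weak Calabi flow trajectory $t\to c_t$.
\end{itemize}
\end{theorem}

$\bullet$ Theorems \ref{thmB} and \ref{thmC} together give Conjecture \ref{conj} for this sequence, with collapse understood as in Theorem \ref{thmB}(ii).

$\bullet$ By \cite{hi,lw}, $\inf\Ca=0$ when $(X,L)$ is K-semistable. The pieces are then csc-K.

$\bullet$ If a smooth Calabi flow exists for all time with scalar curvature bounded in $L^p$, the same description holds along a sequence of times of the flow itself (see the end of Section \ref{sec:min}).

\paragraph{The method.}
The holomorphic sections of $aK_X+bL$ have norms whose logarithms are subharmonic up to a multiple of $1+|S|$. The key step is to find a section that has unit size in the chart and decays fast enough elsewhere to dominate all other sections. H\"ormander's estimate gives a section that is square integrable against one prescribed plurisubharmonic weight. Helly's theorem then gives one section that works for all weights at once. This replaces the $\alpha$-invariant of a fixed background metric, which is not available here.

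The remaining tools are adapted from earlier work. The use of auxiliary Monge--Amp\`ere equations comes from \cite{cc1} and, for mean value inequalities, from \cite{gps}. The computations in Section \ref{sec:second} follow Chen and Cheng \cite{cc1,cc2}; see \cite{ptt} for degenerating families and \cite{lus} for $L^p$ scalar curvature. Section \ref{sec:min} regularizes the proximal step of the K-energy, which is also the starting point of \cite{hi}.

\paragraph{Concluding remarks.}
Our results leave part of Donaldson's picture open. We do not show that the pieces are finite in number, that they are independent of the subsequence, or that their metrics can be extended to complete ones. Nor do we bound the volume of the thick part from below. In Theorem \ref{thmB} it can be empty, as for degenerating flat tori.

\paragraph{Organization of the paper.}
Section \ref{sec:prelim} contains notation and a mean value inequality. The dominating section is constructed in Section \ref{sec:peak}, and Section \ref{sec:second} contains the second order estimates. Theorems \ref{thmA} and \ref{thmB} are proved in Section \ref{sec:limit}, and Theorem \ref{thmC} in Section \ref{sec:min}.

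\section{Preliminaries}\label{sec:prelim}

\subsection{Notation and polarized manifolds}

For a K\"ahler form $\o$ we put
$$\Delta=\tr_\o\ddb,\qquad |\partial f|^2=\tr_\o(i\partial f\wedge\bar\partial f),\qquad Df=\bar\partial\nabla^{1,0}f,\qquad \theta=1+|S_\o|.$$
We write $B_r\subset\mathbb C^n$ for the ball of radius $r$ and $\o_e$ for the Euclidean form. When dealing with an admissible sequence we drop the index $j$ and pass to subsequences freely. Constants $C,c>0$ are independent of $j$, and estimates are meant for large $j$.

By \eqref{adm}, the integers $L^n$ and $K_X\cdot L^{n-1}$ are bounded. By the theorems of Koll\'ar and Matsusaka \cite{km,mat}, only finitely many Hilbert polynomials occur, and a fixed multiple of $L$ is very ample. After rescaling we may thus assume that $L$ is very ample with fixed Hilbert polynomial. Then $K_X+kL$ is very ample for $k\geq n+2$, and $h^0(K_X+kL)$ is independent of $j$.

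Moreover, $\lambda L-K_X$ has a non-zero section for some fixed $\lambda\geq1$. Indeed, let $R\in|K_X+(n+1)L|$ be the ramification divisor of a finite map $\pi:X\to\PP^n$ given by sections of $L$. Then $\pi^*\pi_*R-R$ is effective, and $\pi_*R$ has bounded degree.

We give $L$ a Hermitian metric with curvature $\o$, and $K_X$ the metric induced by $\o$. Away from its zeros, a holomorphic section $y$ of $aK_X+bL$ satisfies
\begin{equation}\label{PL}
\Delta\log|y|^2=aS_\o-bn .
\end{equation}

\subsection{A mean value inequality}

\begin{lemma}\label{lem:yau}
Let $(X,\o)$ be a compact connected K\"ahler manifold, $K\subset X$ a closed set, and $h\geq0$ a continuous function with $\int_Kh^n\o^n<V$. Then there is a K\"ahler form $\o'\in[\o]$ with $\tr_\o\o'\geq nh$ on $K$.
\end{lemma}

\begin{proof}
Choose a smooth $\chi>0$ with $\chi\geq h^n$ on $K$ and $\int_X\chi\o^n=V$. Solve $\o'^n=\chi\o^n$ by Yau's theorem \cite{yau}, and apply the arithmetic-geometric mean inequality.
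\end{proof}

\begin{proposition}\label{prop:mvi}
Suppose $V^{-1}+\int_X\theta^{2n}\o^n\leq A$. Let $G:X\to[-\infty,\infty)$ be continuous, and smooth with $\Delta G\geq-A\theta$ where it is finite. Let $\alpha>0$, and assume that for every smooth $\o$-psh function $w$ there is a smooth $w^\sharp\leq0$ with
$$\Delta w^\sharp\geq\Delta w-A,\qquad\int_Xe^{G-\alpha w^\sharp}\o^n\leq A .$$
Then $G\leq C(n,A,\alpha)$.
\end{proposition}

\begin{proof}
Let $\mu(t)$ be the volume of $K_t=\{G\geq t\}$, so that $\mu(t)\leq Ae^{-t}$. Suppose $\mu(t)>0$. Since $\int_{K_t}\theta^n\o^n\leq A^{1/2}\mu(t)^{1/2}$, Lemma \ref{lem:yau} gives a smooth $\o$-psh $w$ with $\Delta w\geq c\mu(t)^{-1/2n}\theta-n$ on $K_t$. Hence there are uniform $t_0\geq0$ and $C_1$ such that, for $t\geq t_0$, the function $G+C_1\mu(t)^{1/2n}w^\sharp$ has positive Laplacian on $K_t$. Its maximum is attained outside $K_t$, so it is at most $t$ everywhere.

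On $K_{t+r}$ we therefore have $-w^\sharp\geq r/(C_1\mu(t)^{1/2n})$, and
$$\mu(t+r)\leq A\exp\Big(-\frac{\alpha r}{C_1\mu(t)^{1/2n}}\Big)\leq Cr^{-4n}\mu(t)^2,\qquad t\geq t_0,\ r>0.$$
De Giorgi's iteration lemma gives $\mu(t_1)=0$ for a uniform $t_1$. The open set $\{G>t_1\}$ is then empty.
\end{proof}

\subsection{The K-energy and the Mabuchi distance}\label{sec:mab}

Here $(X,\o)$ is fixed, and we normalize $\Kc(0)=0$. The following facts are used only in Section \ref{sec:min}. Chen's inequality \cite{c2,bb} states that
\begin{equation}\label{chen}
\Kc(w)\geq\Kc(u)-\Ca(u)^{1/2}d_2(u,w),\qquad u,w\in\Hc .
\end{equation}
Put $\Ent(u)=V^{-1}\int_X\log(\o_u^n/\o^n)\,\o_u^n$. Darvas' estimates for $d_2$ and the Chen--Tian formula for $\Kc$ (see \cite{bdl}) give
\begin{equation}\label{lin}
|\sup u|+\int_X|u|\,\o_u^n+|\Kc(u)-\Ent(u)|\leq C(1+d_2(0,u)).
\end{equation}
For the last term, recall that the mixed energies of $u-\sup u$ are dominated by $\int_X(\sup u-u)\o_u^n$.

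The space $(\mathcal E^2,d_2)$ is CAT(0). By \cite{bdl}, $\Kc$ extends to a convex lsc functional on it, and every point is a limit of smooth potentials with convergent K-energy. The weak Calabi flow is the gradient flow of this extension in the sense of Mayer \cite{may}, and it is contractive.

For $u\in\Hc$ let $u_t$, $t\in[0,1]$, be the weak geodesic from $u$ to $0$, and let $\dot u\in C^0(X)$ be its initial tangent. Convexity in $t$ and comparison with the subgeodesic $u-t\sup u$ give
\begin{equation}\label{tangent}
u\leq-\dot u\leq\sup u .
\end{equation}
By \cite{c1} (see also the proof of \cite[Proposition 6.1]{bdl}),
\begin{equation}\label{firstvar}
d_2(0,u)^2=V^{-1}\int_X\dot u^2\o_u^n,\qquad \frac{d}{dt}\Big|_{t=0}d_2(0,u+tf)^2=-2V^{-1}\int_Xf\dot u\,\o_u^n .
\end{equation}

\begin{lemma}\label{lem:lip}
On a $C^2$-bounded subset of $\Hc$ where $\o_u\geq c\o$, we have $\|\dot u-\dot u'\|_{C^0}\leq C\|u-u'\|_{C^2}$.
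\end{lemma}

\begin{proof}
Put $\eta=C_1\|u-u'\|_{C^2}$, with $C_1$ so large that $h=u+(u'-u)/\eta$ satisfies $\o_h\geq c\o/2$. By \eqref{tangent} we may assume $0<\eta<1$. For a uniform $C_2$, the path $h_t=(1-t)h+C_2(t^2-t)$ is a subgeodesic. Then $(1-\eta)u_t+\eta h_t$ is a subgeodesic from $u'$ to $0$, so it lies below $u'_t$. Differentiating at $t=0$ gives $\dot u'\geq\dot u-C\eta$. Now exchange $u$ and $u'$.
\end{proof}

Let $\Wc=\{u\in W^{4,p}(X):\o_u>0\}$. This is an open subset of $W^{4,p}\subset C^3$ in which $\Hc$ is dense. By Lemma \ref{lem:lip}, $u\to\dot u$ extends continuously to $\Wc$. Hence \eqref{chen}--\eqref{firstvar} and the first variation formula for $\Kc$ remain valid on $\Wc$.

\section{A dominating section}\label{sec:peak}

In this section we consider an admissible sequence with a non-collapsed chart. Restricting to a coordinate ball, we may assume that $B_2\subset X$ and
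$$\o=\ddb\varphi\ \text{ on }B_2,\qquad|\varphi|\leq C,\qquad\vol(B_1)\geq c .$$
Write $\o^n=\rho\,\o_e^n$. We trivialize $K_X$ by $dz_1\wedge\dots\wedge dz_n$, and $L$ by a frame of squared length $e^{-\varphi}$. A section $y$ of $aK_X+bL$ is then represented by a holomorphic function $\hat y$, with $|y|^2=|\hat y|^2\rho^{-a}e^{-b\varphi}$. We put $\|y\|=\sup_{B_1}|\hat y|$. The space $L^1_{loc}(B_2)$ refers to Lebesgue measure.

\subsection{A Harnack inequality}

A \emph{subsolution} is a continuous function $g:X\to[-\infty,\infty)$ that is smooth with $\Delta g\geq-\theta$ where it is finite. By \eqref{PL}, $(nN)^{-1}\log|y|^2$ is a subsolution, where $N=|a|+|b|\geq1$. So is $w/n$ for every smooth $\o$-psh function $w$.

\begin{lemma}\label{lem:barrier}
Let $E\subset B_1$ be open with $\vol(E)\geq c$. There is a smooth $\o$-psh function $v\leq0$, bounded in $L^1_{loc}(B_2)$, such that every subsolution satisfies
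$$g\leq\sup_Eg-C_0v\quad\text{on }X .$$
\end{lemma}

\begin{proof}
By \eqref{adm} there is a uniform $\eta>0$ with $\int_{X\setminus E}(1+\eta\theta)^n\o^n<V$. Lemma \ref{lem:yau} gives a smooth $\o$-psh $v$ with $\sup v=0$ and $\Delta v\geq n\eta\theta$ outside $E$. With $C_0=2/\eta$, the function $g+C_0v$ attains its maximum in $E$, which proves the inequality.

The function $v$ also attains its maximum in $E$. Thus $\varphi+v$ is psh on $B_2$, bounded above, and at least $-C$ at some point of $B_1$. This gives the $L^1_{loc}$ bound.
\end{proof}

\begin{lemma}\label{lem:E}
There is an open set $E\subset B_1$ with $\vol(E)\geq c$ on which $c\leq\rho\leq C$.
\end{lemma}

\begin{proof}
Let $m$ be a median of $\rho$ on $B_1$ with respect to $\o^n$. Take a section $s$ of $K_X+(n+2)L$ with $\|s\|=1$. Lemma \ref{lem:barrier}, applied to the set $B_1\cap\{\rho>m/2\}$, gives
$$\log|\hat s|^2\leq\log\rho-\log m-Cv+C\quad\text{on }B_2.$$
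Average this over a ball of radius $1/2$ centered at a point of $\bar B_1$ where $|\hat s|=1$. The average on the left is non-negative. The average of $\log\rho$ is at most $C$, by Jensen's inequality and the volume bound. Hence $m\leq C$. We take $E=B_1\cap\{c'<\rho<2m\}$ with $c'$ small.
\end{proof}

From now on we fix this set $E$ and the corresponding $v$ and $C_0$. Let $\Sc$ be the convex set of subsolutions that are non-positive on $E$. Every $g\in\Sc$ satisfies $g\leq-C_0v$. If $0<\|y\|\leq1$, then $\log|y|^2\leq CN$ on $E$, so that
\begin{equation}\label{harnack}
\log|y|^2=CN(1+g_y)\quad\text{for some }g_y\in\Sc .
\end{equation}

Apply this first to the section $s$ above. We get $\log|\hat s|^2\leq\log\rho-Cv+C$, so $\hat s$ is locally bounded on $B_2$ by the sub-mean value inequality. As $\|s\|=1$, the function $\log|\hat s|$ is bounded in $L^1_{loc}(B_2)$. By the same inequality and the volume bound, so is $\log\rho$. Now \eqref{harnack} and the sub-mean value inequality give, for every section $y$,
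\begin{equation}\label{doubling}
\sup_{B_r}|\hat y|\leq e^{C_rN}\|y\|,\qquad r<2 .
\end{equation}
In particular, sections of fixed degree with $\|y\|=1$ subconverge on $B_2$ to non-zero holomorphic functions.

\subsection{Algebraic coordinates}

The next lemma is a version of Siegel's counting argument.

\begin{lemma}\label{lem:siegel}
There are $k_0$ and sections $y_0,\dots,y_n$ of $k_0L$ such that the functions $\hat y_i$ converge on $B_2$, and the limit map $[\hat y_0:\dots:\hat y_n]$ has generic rank $n$.
\end{lemma}

\begin{proof}
For each $k$ choose $\binom{k+n}{n}$ sections of $kL$ that are orthonormal in $L^2(B_1,\o_e^n)$. By \eqref{doubling} and a diagonal argument they converge to orthonormal families, spanning spaces $V_k\subset\mathcal O(B_2)$. Elements of $V_k$ satisfy \eqref{doubling} with $N=k$. By the three circles theorem, a non-zero element of $V_k$ vanishes to order at most $Ck$ at each point of $B_{1/8}$.

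Fix $0\neq h\in V_1$. Among the meromorphic functions $f/h^k$, with $f\in V_k$ and $k\geq1$, choose a maximal family $x_1,\dots,x_r$ with generically independent differentials. Near a general point of $B_{1/8}$, every $f/h^k$ is a function of $x_1,\dots,x_r$. The bound on vanishing orders then gives $\dim V_k=O(k^r)$, hence $r=n$. Multiplying by powers of $h$, we bring $x_1,\dots,x_n$ to a common denominator $h^{k_0}$.
\end{proof}

\subsection{Construction of the section}

\begin{proposition}\label{prop:peak}
There is a section $\zeta$ of a fixed power of $L$ such that $\|\zeta\|=1$ and
$$\log|\zeta|^2+g\leq C\quad\text{on }X,\ \text{ for all }g\in\Sc .$$
\end{proposition}

\begin{proof}
For a smooth $\o$-psh function $w$ put
$$w^\sharp=w-\sup_{B_1}w+nC_0v .$$
By Lemma \ref{lem:barrier}, $w^\sharp\leq0$. The function $w^\sharp$ is $(1+nC_0)\o$-psh, and $\Delta w^\sharp\geq\Delta w-n^2C_0$. On $B_2$ the psh function $\varphi+w-\sup_{B_1}w$ is at most $C-nC_0v$, and its supremum over $B_1$ is bounded. So the $w^\sharp$ are bounded in $L^1_{loc}(B_2)$, uniformly in $w$. By the uniform version of Skoda's theorem \cite{ze}, there is $\alpha_0\in(0,1]$ such that
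\begin{equation}\label{skoda}
\int_{B_1}e^{-2\alpha_0W}\o_e^n\leq C\quad\text{for every convex combination $W$ of functions }w^\sharp .
\end{equation}

\noindent{\bf Step 1.} Fix $A>0$. We find $k$ and a point $x_0\in B_1$ with the following property: for every such $W$ there is $s\in H^0(K_X+kL)$ with
\begin{equation}\label{L2}
\hat s(x_0)=1,\qquad\int_X|s|^2e^{-Av-\alpha_0W}\o^n\leq C .
\end{equation}

Let $b=\log\sum|y_i|^2$, with the $y_i$ from Lemma \ref{lem:siegel}. Then $k_0\o+\ddb b\geq0$ on $X$, and $b\leq C_1(1-v)$ by \eqref{harnack}. On a fixed small ball $U\Subset B_1$ we have $|b|\leq C$ and $k_0\o+\ddb b\geq c\o_e$. Choose $x_0$ in the concentric ball of half the radius, with $v(x_0)\geq-C$. Choose a fixed cutoff function $\xi\in C_c^\infty(U)$ that equals $1$ near the closure of this smaller ball. For a fixed large $m$, the current
$$m(k_0\o+\ddb b)+\ddb\big(n\xi\log|z-x_0|^2\big)$$
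is positive on $X$ and dominates $\o_e$ on $U$. Put $A'=A+mC_1$ and
$$\Psi=mb+n\xi\log|z-x_0|^2+A'v+\alpha_0W .$$
Fix an integer $k\geq mk_0+A'+nC_0+2$. Then $k\o+\ddb\Psi$ dominates $\o$ on $X$ and $\o_e$ on $U$.

The Ohsawa--Takegoshi theorem \cite{ot}, with weight $2A'(\varphi+v)$, gives $f\in\mathcal O(U)$ with $f(x_0)=1$ and $\int_U|f|^2e^{-2A'v}\o_e^n\leq C$. In particular $f$ is bounded on the support of $\xi$. By \eqref{skoda} and the Cauchy--Schwarz inequality,
$$\int_{\operatorname{supp}\xi}|f|^2e^{-A'v-\alpha_0W}\o_e^n\leq C .$$
Regard $\xi f$ as a smooth $kL$-valued $(n,0)$-form. The H\"ormander--Demailly estimate for $(n,1)$-forms \cite{dem} involves only the curvature $k\o+\ddb\Psi$, and not the Ricci curvature. It gives $s'$ with $\bar\partial s'=\bar\partial(\xi f)$ and $\int_X|s'|^2e^{-\Psi}\o^n\leq C$. The logarithmic pole forces $s'(x_0)=0$. Since $e^{-mb-A'v}\geq ce^{-Av}$, the section $s=\xi f-s'$ satisfies \eqref{L2}.

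\medskip\noindent{\bf Step 2.} We make $s$ independent of the weight. Let $d$ be the real dimension of $H^0(K_X+kL)$, and put $\alpha=\alpha_0/(d+1)$. With $C$ as in \eqref{L2}, consider the compact convex sets
$$\mathcal C_w=\Big\{s:\ \hat s(x_0)=1,\ \int_X|s|^2e^{-Av-\alpha w^\sharp}\o^n\leq C\Big\}.$$
Given $w_0,\dots,w_d$, let $W$ be the average of the $w_i^\sharp$. As these are non-positive, $\alpha_0W\leq\alpha w_i^\sharp$ for every $i$. By Step 1 the sets $\mathcal C_{w_0},\dots,\mathcal C_{w_d}$ have a common point. By Helly's theorem there is a section $s$ that belongs to every $\mathcal C_w$. It satisfies $1\leq\|s\|\leq C$, because $\int_{B_2}|\hat s|^2\o_e^n\leq C$.

\medskip\noindent{\bf Step 3.} Fix a section $s_-$ of $\lambda L-K_X$ with $\|s_-\|=1$. By \eqref{harnack}, $\log|s_-|^2=C_2(1+g_-)$ with $g_-\in\Sc$, where $C_2$ does not depend on $A$. We carry out Steps 1 and 2 with $A=(C_2+1)C_0$. For $g\in\Sc$ let
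$$G=\log|s|^2+C_2g_-+g .$$
Then $\Delta G\geq-C\theta$ and $e^G\leq|s|^2e^{-Av}$. Proposition \ref{prop:mvi} gives $G\leq C$, uniformly in $g$. Finally, $\hat s$ and $\hat s_-$ have non-zero limits, so $\|ss_-\|\geq c$. We take $\zeta=ss_-/\|ss_-\|$.
\end{proof}

Combining Proposition \ref{prop:peak} with \eqref{harnack}, we obtain the form in which $\zeta$ will be used. If $y$ has fixed degree and $\|y\|\leq C$, then for a fixed integer $\ell$,
\begin{equation}\label{dominate}
|\zeta^\ell y|\leq C\quad\text{on all of }X .
\end{equation}

\section{Second order estimates}\label{sec:second}

The first estimate is global. It needs an upper bound for the sections involved, but no lower bound.

\begin{lemma}\label{lem:schwarz}
Let $s_0,\dots,s_N$ be sections of $K_X+kL$, $k\geq0$, that embed $X$ in $\PP^N$. Let $\beta$ be the pullback of the Fubini--Study form, and let $q=\log\sum|s_i|^2$. If $q\leq A$ and $\int_X\theta^p\o^n\leq A$, then
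$$\int_X\big(e^{pq}\tr_\o\beta\big)^p\o^n\leq C(n,p,k,A).$$
\end{lemma}

\begin{proof}
Put $T=\tr_\o\beta$ and $H=e^{pq}T$. We have $\ddb q=\beta+\Ric\o-k\o$. For a $(1,1)$-form $\gamma$ let $Q(\gamma)=T\tr_\o\gamma-\langle\gamma,\beta\rangle$. Then $Q(\gamma)\o^n=n(n-1)\gamma\wedge\beta\wedge\o^{n-2}$, and $0\leq Q(i\partial f\wedge\bar\partial f)\leq T|\partial f|^2$. The bisectional curvature of $\PP^N$ is at most $2$, so the Chern--Lu inequality gives
$$\Delta\log T\geq\frac{\langle\Ric\o,\beta\rangle}{T}-2T\geq\Delta q-\frac{Q(\ddb q)}{T}-3T .$$
Since $\Delta q=T+S_\o-kn$ and $p\geq3$, it follows that
$$\Delta\log H\geq-\frac{Q(\ddb q)}{T}+T-C\theta .$$
Multiply by $H^{p-1}$ and integrate. The left side becomes $-(p-1)\int H^{p-1}|\partial\log H|^2\o^n$. The form $\beta\wedge\o^{n-2}$ is closed and $H^{p-1}/T=H^{p-2}e^{pq}$, so
\begin{align*}
-\int\frac{H^{p-1}}{T}Q(\ddb q)\,\o^n&=\int\frac{H^{p-1}}{T}\Big((p-2)\re Q(i\partial\log H\wedge\bar\partial q)+p\,Q(i\partial q\wedge\bar\partial q)\Big)\o^n\\
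&\geq-\frac{(p-2)^2}{4p}\int H^{p-1}|\partial\log H|^2\o^n .
\end{align*}
As $(p-2)^2/4p\leq p-1$, we obtain $\int H^{p-1}T\,\o^n\leq C\int H^{p-1}\theta\,\o^n$. We conclude by $T\geq cH$ and H\"older's inequality.
\end{proof}

The second estimate is local.

\begin{lemma}\label{lem:local}
Let $\o=\ddb\varphi$ be a K\"ahler form on $B_2$, and let $F=\log(\o^n/\o_e^n)$. Suppose that $|\varphi|+|F|\leq A$ and $\int_{B_2}\big((\tr_\o\o_e)^p+\theta^p\big)\o_e^n\leq A$. Then $\o\geq c\o_e$ on $B_1$ and $\|\varphi\|_{W^{4,p}(B_1)}\leq C$, where $c$ and $C$ depend only on $n,p,A$.
\end{lemma}

\begin{proof}
We have $\Ric\o=-\ddb F$ and $\Delta F=-S$. Put $P=e^{F/2}|\partial F|^2$. In the Bochner formula for $P$, the Ricci term cancels against the mixed Hessian term coming from the factor $e^{F/2}$. What remains is
$$\Delta P=e^{F/2}\Big(\big|\nabla_i\nabla_kF+\tfrac12F_iF_k\big|^2+|\ddb F|^2-2\re\langle\partial S,\partial F\rangle\Big)-\tfrac12SP .$$
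For $N=\tr_{\o_e}\o\geq c$, the Aubin--Yau inequality gives $\Delta\log N\geq-|\ddb F|$. Thus, for a suitable constant $C_1$, the function $Z=P+\log N+C_1$ satisfies $Z\geq1+P$ and
$$\Delta Z\geq-2e^{F/2}\re\langle\partial S,\partial F\rangle-C\theta Z .$$

Multiply by $\eta^2Z^{a-1}$, where $\eta$ is a cutoff function and $a\geq2$, and integrate against $\o^n$. In the first term on the right we move the derivative off $S$, and use $\Delta F=-S$ and $|\partial F|\leq CZ^{1/2}$. This term is then bounded in absolute value by
$$C\int\Big(\theta Z^{1/2}|\partial(\eta^2Z^{a-1})|+\theta^2\eta^2Z^a\Big)\o^n .$$
After absorbing the terms containing $\partial Z$, we get
$$\int|\partial(\eta Z^{a/2})|^2\o^n\leq Ca^2\|\eta\|_{C^1}^2\int_{\operatorname{supp}\eta}(\theta^2+\tr_\o\o_e)Z^a\,\o^n .$$

Since $N\leq C(\tr_\o\o_e)^{n-1}$ and $p\geq2n(n-1)$, the function $N$ is bounded in $L^{2n}$. The Euclidean Sobolev inequality and H\"older's inequality give, for compactly supported $f$,
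$$\|f\|^2_{L^{4n/(2n-1)}}\leq C\|\nabla f\|^2_{L^{4n/(2n+1)}}\leq C\|N\|_{L^{2n}}\int|\partial f|^2\o^n .$$
Therefore
$$\|\eta^2Z^a\|_{L^{2n/(2n-1)}}\leq Ca^2\|\eta\|_{C^1}^2\|Z^a\|_{L^{p/(p-2)}(\operatorname{supp}\eta)} .$$
As $p>4n$, we have $p/(p-2)<2n/(2n-1)$. Moser iteration, followed by the usual interpolation, bounds $\sup_{B_{3/2}}Z$ by $C\|Z\|_{L^1(B_{7/4})}$. This last norm is bounded, as one sees by testing $\Delta F=-S$ against $\eta^2(F+A)$.

Thus $c\o_e\leq\o\leq C\o_e$ and $|\nabla F|\leq C$ on $B_{3/2}$. The Evans--Krylov estimate for a H\"older right hand side \cite{wa} bounds $\varphi$ in $C^{2,\alpha}$ on a smaller ball. Then $\Delta F=-S$ bounds $F$ in $W^{2,p}\subset C^{1,\alpha}$. Differentiating $\log\det(\varphi_{k\bar l})=F$ once and then twice, we bound $\varphi$ in $C^{3,\alpha}$ and then in $W^{4,p}$.
\end{proof}

\section{The limit varieties}\label{sec:limit}

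We say that a chart $f_j$ \emph{meets} a piece $(M,\iota_j)$ if there are compact sets $K,K'$ with $f_j(K)\cap\iota_j(K')\neq\emptyset$ for infinitely many $j$. A piece is \emph{saturated} if every chart of a subsequence that meets it is absorbed by it, in the sense of Theorem \ref{thmA}, along a further subsequence.

\begin{theorem}\label{thm:piece}
Given a non-collapsed chart of an admissible sequence, some subsequence has a saturated piece that meets it. If the $\o_j$ are csc-K, the convergence on the piece is smooth.
\end{theorem}

\begin{proof}
We use the notation of Section \ref{sec:peak}.

\medskip\noindent{\bf Step 1. The variety.} Multiply the sections of Lemma \ref{lem:siegel} by a large fixed power of $\zeta$. By \eqref{dominate} we obtain sections $\sigma_0,\dots,\sigma_n$ of some fixed $mL$ with $|\sigma_i|\leq C|\zeta|$. Perturb them by sections of sup norm at most $1/j$ so that they have no common zero. Then
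\begin{equation}\label{sigma}
\sum|\sigma_i|^2\leq C|\zeta|^2+C/j\leq C\quad\text{on }X .
\end{equation}
The map $\pi=[\sigma_0:\dots:\sigma_n]:X\to\PP^n$ is finite, of fixed degree. On $B_2$ the $\hat\sigma_i$ converge and define a limit map of generic rank $n$.

Let $x_1,\dots,x_n$ be the affine coordinates on $\PP^n$, and let
$$\Jc=\sigma_0^{n+1}\pi^*(dx_1\wedge\dots\wedge dx_n)\in H^0(K_X+(n+1)mL)$$
be the Jacobian section. Then $\hat\Jc$ has a non-zero limit on $B_2$. The sum of the hyperplane at infinity and $\pi_*\operatorname{div}(s_-\Jc)$ is a divisor of fixed degree. These divisors subconverge to a divisor $\{P=0\}$, where $P$ is a homogeneous polynomial. Put $\Omega=\{P\neq0\}\subset\mathbb C^n$.

Exhaust $\Omega$ by smoothly bounded domains. Over each of them $\pi$ is an unramified covering for large $j$, and there are only finitely many coverings of the given degree. A diagonal argument gives a finite unramified covering $\tilde M\to\Omega$. It also gives isomorphisms $\iota_j$ over $\Omega$, defined above larger and larger domains, from $\tilde M$ to the covering $\pi$. By the Riemann existence theorem \cite[XII.5.1]{sga}, every component of $\tilde M$ is a smooth affine variety.

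Choose $z_1\in B_1$ at which the limit map is a local biholomorphism into $\Omega$. The points $\iota_j^{-1}(z_1)$ subconverge to a point of some component $M$. There is then a fixed ball $B'\subset M$ such that $\iota_j(B')\subset B_1$ and $\sum|\sigma_i|^2\geq c$ on $\iota_j(B')$. From now on we restrict $\iota_j$ to $M$ and omit it from the notation. The form $\beta_0=\pi^*\o_{FS}$ is a fixed K\"ahler metric on $M$.

\medskip\noindent{\bf Step 2. The potential.} By \eqref{sigma} we can choose a constant $C$ so that $U=C-\log\sum|\sigma_i|^2\geq1$ on $X$. We have $m\o=\beta_0+\ddb U$. Integration by parts on $X$ gives
$$\frac12\int_XU^{-3/2}\,i\partial U\wedge\bar\partial U\wedge\beta_0^{n-1}=\int_XU^{-1/2}(m\o-\beta_0)\wedge\beta_0^{n-1}\leq C .$$
So $U^{1/4}$ has bounded Dirichlet energy on $(M,\beta_0)$, and it is bounded on $B'$. By the Poincar\'e inequality, $U^{1/2}$ is bounded in $L^1_{loc}(M)$. The function $U+\log(1+|x|^2)$ is positive and psh. The local maximum principle with exponent $1/2$ \cite[Theorem 9.20]{gt} shows that $U$ is locally bounded on $M$.

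Thus $c\leq|\sigma_0|\leq C$ on compact subsets of $M$, and the potential $-m^{-1}\log|\sigma_0|^2$ of $\o$ is locally bounded. By \eqref{sigma} we also have $|\zeta|\geq c$ on compact subsets.

\medskip\noindent{\bf Step 3. The volume form.} By \eqref{dominate}, $|\Jc|$ and $|s_-|$ are locally bounded on $M$. Consider the holomorphic functions
$$(s_-\Jc)^m/\sigma_0^{\lambda+(n+1)m}.$$
On any compact subset of $M$ they are bounded, and they have no zeros for large $j$. On $B'$ they have a non-zero limit. By Hurwitz's theorem they are locally bounded away from zero. Hence $c\leq|\Jc|\leq C$ on compact subsets. In the coordinates $x$ we have $|\Jc|^2=|\sigma_0|^{2(n+1)}\o_e^n/\o^n$. So $\log(\o^n/\o_e^n)$ is locally bounded on $M$.

\medskip\noindent{\bf Step 4. The metric.} For a large fixed $\ell$, the sections $s_i=\zeta^\ell\Jc\sigma_i$, $0\leq i\leq n$, are bounded on $X$. Add further sections $s_{n+1},\dots,s_N$, with $\sum_{i>n}|s_i|^2\leq1$, so that the whole family embeds $X$. In the notation of Lemma \ref{lem:schwarz}, on compact subsets of $M$ we have $q\geq-C$ and
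$$\beta\geq\Big(e^{-q}\sum_{i\leq n}|s_i|^2\Big)^2\beta_0\geq c\beta_0 .$$
That lemma bounds $\tr_\o\beta_0$ in $L^p_{loc}(M)$. By Lemma \ref{lem:local}, the metrics subconverge in $C^1_{loc}$ and weakly in $W^{2,p}_{loc}$ to a K\"ahler metric $\o_M$. If the scalar curvatures are constant, elliptic bootstrapping gives smooth convergence.

Since $\int_M\o_M\wedge\beta_0^{n-1}<\infty$, the Skoda--El Mir theorem extends $\pi_*\o_M$ to a closed positive current $\Theta$ on $\PP^n$. Let $\bar M$ be a smooth projective compactification of $M$ to which $\pi$ extends as a morphism. As $\o_M\leq\pi^*\Theta$ on $M$, the form $\o_M$ has finite mass on $\bar M$, and it extends by the same theorem. So $M$ is a piece. It meets the given chart by construction.

\medskip\noindent{\bf Step 5. Saturation.} Let $f_j$ be a chart, modelled on $Y$, that meets the piece. Along a subsequence there are points $z_j\to z\in Y$ with $f_j(z_j)$ in a fixed compact subset of $M$. Trivialize $f_j^*L$ locally by frames whose lengths are bounded above and below. The transition functions subconverge. By \eqref{sigma}, the $f_j^*\sigma_i$ subconverge to sections $\sigma_i'$ of a limit line bundle on $Y$. By Step 2, $P(\sigma')$ does not vanish at $z$. Let $Z\subset Y$ be its zero set, so that $Y\setminus Z$ is connected.

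Let $K''\subset Y\setminus Z$ be a compact connected neighborhood of $z$. The sets $\pi(f_j(K''))$ stay in a compact subset of $\Omega$. By connectedness, $f_j(K'')$ stays in a compact subset of $M$. Finally, let $h$ be a local equation of $Z$. Since $f_j^*\o_j$ has bounded potentials, the Chern--Levine--Nirenberg inequality shows that $\{|h|<\delta\}$ has locally volume at most $C/|\log\delta|$. Hence the chart is absorbed.
\end{proof}

\begin{theorem}\label{thm:decomp}
Every admissible sequence has a subsequence with pieces as in Theorem \ref{thmB}.
\end{theorem}

\begin{proof}
We choose saturated pieces $M_1,M_2,\dots$ along successive subsequences. Given $M_1,\dots,M_a$, consider all saturated pieces of further subsequences that meet none of them. If there are none, we stop. Otherwise we choose $M_{a+1}$ among them with at least half the supremum of their volumes. By \eqref{adm} the sum of the volumes of the $M_a$ is finite. Pass to a diagonal subsequence. Restricting the $\iota_j^a$ to slowly increasing exhaustions, and using slowly increasing numbers of pieces, we obtain (i).

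Suppose (ii) fails. Then some chart has a coordinate ball $B_1$ with $\vol(f_j(B_1)\setminus X_j^{\rm thick})\geq\vep>0$ along a subsequence. By Theorem \ref{thm:piece}, a saturated piece $M'$ of a further subsequence absorbs this ball. The piece $M'$ must meet some $M_a$. Otherwise the construction could not have stopped, and the volume of $M'$ would be at most twice that of $M_{a+1}$ for every $a$, hence zero. Now $M'$ is itself a chart, so along a subsequence it is absorbed by $M_a$. Then the ball is absorbed by $M_a$, which is a contradiction.
\end{proof}

\section{Minimizing the Calabi energy}\label{sec:min}

We return to a fixed $(X,L,\o)$ and to the notation of Section \ref{sec:mab}. Norms, Laplacians and the operator $D$ now refer to $\o_u$, unless stated otherwise. We write $R_u=S_{\o_u}-\bar S$.

\subsection{Estimates in a fixed class}

Part (ii) of the next lemma is the compactness theorem of Chen and Cheng \cite{cc2}, in the $L^p$ form of \cite{lus}. For us the important point is that (i) is linear in $A$.

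\begin{lemma}\label{lem:C0}
Let $A\geq1$, and let $u\in\Wc$ satisfy $|\sup u|+\int_X|u|\o_u^n+\Ent(u)\leq A$.
\begin{itemize}
\item[(i)] We have $\inf u\geq-CA\big(1+\|(R_u)_+\|_{L^{2n}}\big)^{2n}$, where $C$ depends only on $(X,\o)$.
\item[(ii)] If also $\|R_u\|_{L^p}\leq A$, then $\o_u\geq c\o$ and $u$ is bounded in $W^{4,p}(X,\o)$, with constants depending only on $A,p$ and $(X,L,\o)$.
\end{itemize}
\end{lemma}

\begin{proof}
By density we may assume that $u$ is smooth. Let $F=\log(\o_u^n/\o^n)$, and fix $\kappa\geq1$ with $\pm\Ric\o\leq(\kappa-1)\o$. The functions $G_\pm=\pm F-\kappa u$ satisfy
$$\Delta G_\pm\geq\mp S_{\o_u}-\kappa n+\tr_{\o_u}\o .$$
By Skoda's theorem, there is $\vep\in(0,1]$ such that $\int_Xe^{-4\vep v}\o^n\leq C$ for all $\o$-psh $v$ with $\sup v=0$.

Let $f=1+\kappa n+(S_{\o_u})_+$. The set $K=\{G_+\geq t\}$ has $\o_u^n$-volume at most $CA/t$. For $t=C'A\|f\|_{L^{2n}}^{2n}$ with $C'$ large, this gives $\int_K(f/\vep)^n\o_u^n<V$. By Lemma \ref{lem:yau} there is $v\in\Hc$ with $\sup v=0$ and $\tr_{\o_u}\o_v\geq nf/\vep$ on $K$. Then $\Delta(G_++\vep v)>0$ on $K$, so $G_++\vep v\leq t$ on $X$. In other words,
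\begin{equation}\label{density}
\o_u^n\leq e^{t+\kappa u-\vep v}\o^n .
\end{equation}

Let $w\in\Hc$ solve $\o_w^n=e^{\kappa w-\vep v}\o^n$. The maximum principle gives $w\leq0$, and integrating the equation gives $\sup w\geq-C$. By Ko\l odziej's estimate \cite{ko}, $w\geq-C$. At a minimum point of $u-w$ we have $\o_u^n\geq\o_w^n$, so \eqref{density} gives $u\geq w-t/\kappa$. This proves (i).

In case (ii), $u$ is bounded by (i), and $e^F$ is bounded in $L^4(\o^n)$ by \eqref{density}. For a smooth $\o_u$-psh function $w$ put $w^\sharp=w-\sup w$. Then $u+w^\sharp$ is $\o$-psh with bounded supremum, so $e^{-\vep w^\sharp}$ is bounded in $L^2(\o^n)$. It follows that $\int_Xe^{G_\pm-\vep w^\sharp}\o_u^n\leq C$. Proposition \ref{prop:mvi}, applied to $\o_u$, gives $|F|\leq C$. Now apply Lemma \ref{lem:schwarz} to a fixed basis of sections of a very ample $K_X+kL$. Here $q$ is bounded, since it differs from $-F-ku$ by a fixed function. Lemma \ref{lem:local} finishes the proof.
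\end{proof}

\subsection{A regularized proximal step}

Let $a,b\geq\sup|R_0|$ be constants, to be fixed below. For $u\in\Wc$ define a convex $C^1$ functional on $L^p$ by
$$\Qc_u(f)=V^{-1}\int_X\big(f^2+(-f-b)_+^p\big)\o_u^n+\Big(V^{-1}\int_X(f-a)_+^p\,\o_u^n\Big)^{4n}.$$
For $\tau\geq1$ and $0<\nu\leq1$ put
$$\mathcal G_\tau(u)=\Kc(u)+\frac{d_2(0,u)^2}{2\tau},\qquad\mathcal F_{\tau,\nu}(u)=\mathcal G_\tau(u)+\nu\Qc_u(R_u).$$

\begin{proposition}\label{prop:prox}
One can choose $a$ and $b$, independently of $\tau$ and $\nu$, so that the following holds. The functional $\mathcal F_{\tau,\nu}$ has a minimizer $u\in\Wc\cap C^5$. The $L^2(V^{-1}\o_u^n)$-gradient $\gamma$ of $\Qc_u$ at $R_u$ lies in $W^{2,2}$, and
\begin{equation}\label{key}
\Qc_u(R_u)+\nu V^{-1}\int_X|D\gamma|^2\o_u^n\leq\frac{d_2(0,u)^2}{\tau^2}\leq C .
\end{equation}
\end{proposition}

\begin{proof}
{\bf Step 1. Existence.} Suppose $\mathcal F_{\tau,\nu}(u)\leq\mathcal F_{\tau,\nu}(0)+1$. The right side is at most $\Ca(0)+1$. By \eqref{chen} and \eqref{lin},
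\begin{equation}\label{sublevel}
d_2(0,u)+|\sup u|+\int_X|u|\o_u^n+\Ent(u)\leq C_1\tau,
\end{equation}
where $C_1$ is independent of $a,b,\tau,\nu$. We fix $a\geq C_1$.

Along a minimizing sequence, $\|R_u\|_{L^p}$ is bounded. By Lemma \ref{lem:C0}(ii), a subsequence converges in $C^3$ and weakly in $W^{4,p}$ to some $u\in\Wc$. The scalar curvatures converge weakly in $L^p$, and the volume forms converge uniformly. By convexity of $\Qc_u$, the limit $u$ is a minimizer. Write $R=R_u$.

\medskip\noindent{\bf Step 2. Regularity.} We have $\gamma=\Phi'(R)$, where
$$\Phi(x)=x^2+(-x-b)_+^p+c_u(x-a)_+^p,\qquad c_u=4n\Big(V^{-1}\int_X(R-a)_+^p\o_u^n\Big)^{4n-1}.$$
The variation of the scalar curvature in the direction $f$ is $-\Delta^2f-\langle\Ric\o_u,\ddb f\rangle$. By \eqref{firstvar}, the Euler--Lagrange equation says that for all $f\in W^{4,p}$,
\begin{equation}\label{EL}
\int_X\Big(R+\frac{\dot u}{\tau}\Big)f\,\o_u^n=\nu\int_X\Big(\Phi(R)\Delta f-\gamma\big(\Delta^2f+\langle\Ric\o_u,\ddb f\rangle\big)\Big)\o_u^n .
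\end{equation}

In this step constants may depend on $u,\tau,\nu$. Note that $|R|^{p-1}\leq C(1+|\gamma|)$, even if $c_u=0$, because then $R\leq a$. Given $h\in W^{2,p}$ of mean zero, let $f\in W^{4,p}$ be the mean zero solution of $\Delta f=h$. Then \eqref{EL} gives
\begin{equation}\label{dual}
\Big|\int_X\gamma\,\Delta h\,\o_u^n\Big|\leq C\int_X(1+|\Ric\o_u|)^p\big(|f|+|\ddb f|\big)\o_u^n .
\end{equation}
For small $\alpha>0$ we have $\|f\|_{C^2}\leq C\|h\|_{C^\alpha}\leq C\|\Delta h\|_{L^{n+1}}$. By duality $\gamma\in L^{(n+1)/n}$, and so $R\in L^m$ for some $m>p$.

Suppose now that $R\in L^m$ with $m>p$. The linear equation for $\log(\o_u^n/\o^n)$ shows that $\Ric\o_u\in L^m$. By \eqref{dual} and the Calder\'on--Zygmund estimate, $\Delta\gamma\in L^{m/p}$, hence $\gamma\in W^{2,m/p}$. If $p/m\leq1/n$, the Sobolev embedding shows that $R$ lies in every $L^{m'}$ with $m'<\infty$. Otherwise it gives $R\in L^{m'}$, where
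$$\frac1m-\frac1{m'}=\frac1{p-1}\Big(\frac1n-\frac1m\Big)\geq\frac1{p-1}\Big(\frac1n-\frac1p\Big).$$
After finitely many steps we find that $\gamma\in W^{2,m}$ for all $m<\infty$. Since $\Phi\in C^4$ and $\Phi''\geq2$, the same holds for $R$. Elliptic regularity gives $u\in W^{6,m}\subset C^5$ for large $m$.

\medskip\noindent{\bf Step 3. The inequality.} We may now integrate by parts in \eqref{EL}. By the usual formula for the Lichnerowicz operator, the right side equals $-\nu\re\int\langle D\gamma,Df\rangle\o_u^n$. By density we can take $f=\gamma$. The convexity of $\Qc_u$ then gives
\begin{equation}\label{convex}
\nu V^{-1}\int_X|D\gamma|^2\o_u^n=V^{-1}\int_X\gamma\Big(-\frac{\dot u}{\tau}-R\Big)\o_u^n\leq\Qc_u\Big(-\frac{\dot u}{\tau}\Big)-\Qc_u(R).
\end{equation}

Let $y=\max(0,-\inf u)/\tau$. By \eqref{tangent} and \eqref{sublevel} we have $-y\leq-\dot u/\tau\leq a$. Hence, by \eqref{firstvar},
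\begin{equation}\label{Qbound}
\Qc_u\Big(-\frac{\dot u}{\tau}\Big)\leq\frac{d_2(0,u)^2}{\tau^2}+(y-b)_+^p\leq C_1^2+y^p .
\end{equation}
Together with \eqref{convex} this gives $\|R_+\|_{L^p}\leq C(1+y^{1/4n})$. Lemma \ref{lem:C0}(i) and \eqref{sublevel} now give $y\leq C(1+y^{1/2})$. Thus $y\leq C_2$, where $C_2$ is independent of $b,\tau,\nu$. We fix $b\geq C_2$. Then \eqref{key} follows from \eqref{convex} and \eqref{Qbound}.
\end{proof}

\subsection{Extremal pieces}

\begin{theorem}\label{thm:min}
There are $u_j\in\Hc$ and $\tau_j\to\infty$ with properties (i)--(iii) of Theorem \ref{thmC}.
\end{theorem}

\begin{proof}
Put $I=(\inf\Ca)^{1/2}$ and
$$I'=\max\Big(0,\ \limsup_{w\in\Hc,\ d_2(0,w)\to\infty}\frac{-\Kc(w)}{d_2(0,w)}\Big).$$
By \eqref{chen} we have $I'\leq I$. Moreover, for every $\vep>0$,
\begin{equation}\label{lower}
\Kc\geq-(I'+\vep)\,d_2(0,\cdot)-C_\vep
\end{equation}
on $\Hc$, and hence on $\mathcal E^2$. There are $\tau_j\to\infty$ and $w_j\in\Hc$ with
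$$\mathcal G_{\tau_j}(w_j)\leq-\tfrac12I'^2\tau_j+o(\tau_j).$$
Indeed, if $I'>0$ we take a sequence realizing the $\limsup$ and put $\tau_j=d_2(0,w_j)/I'$. If $I'=0$ we take $w_j=0$.

Choose $\nu_j\in(0,1]$ with $\nu_j\Qc_{w_j}(R_{w_j})\leq1$. Let $u_j'$ and $u_j$ be the minimizers of $\mathcal F_{\tau_j,\nu_j}$ and $\mathcal F_{\tau_j,1}$ given by Proposition \ref{prop:prox}. By \eqref{key}, $\Qc_{u_j'}(R_{u_j'})\leq C$. Therefore
\begin{equation}\label{almostmin}
\mathcal G_{\tau_j}(u_j)\leq\mathcal G_{\tau_j}(u_j')+C\leq\mathcal G_{\tau_j}(w_j)+C+1\leq-\tfrac12I'^2\tau_j+o(\tau_j).
\end{equation}
Comparing with \eqref{lower}, we find that $d_2(0,u_j)/\tau_j\to I'$. Let $\gamma_j$ be the gradient associated with $u_j$. Now \eqref{key} gives
$$I^2\leq\Ca(u_j)\leq\Qc_{u_j}(R_{u_j})+V^{-1}\int_X|D\gamma_j|^2\o_{u_j}^n\leq I'^2+o(1).$$
It follows that $I'=I$, an equality also contained in \cite{hi,lw}, and that $\Ca(u_j)\to I^2$. It also follows that $\|D\gamma_j\|_{L^2}\to0$, and that $(R_{u_j}-a)_+$ and $(-R_{u_j}-b)_+$ tend to zero in $L^p$.

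By the formula for $\Phi'$, the functions $g_j=\bar S+\gamma_j/2$ satisfy
\begin{equation}\label{almostext}
\|g_j-S_{\o_{u_j}}\|_{L^1}\to0,\qquad\|Dg_j\|_{L^2}\to0 .
\end{equation}
All these properties, and \eqref{almostmin}, persist when we replace $u_j$ and $g_j$ by sufficiently close smooth approximations. This proves (i).

For (ii), work in a coordinate ball of a piece $M$, and write $h_j$ for the matrix of the metric. The $h_j$ converge to a limit $h$ in $C^1$, and the scalar curvatures converge weakly in $L^p$ to the scalar curvature $S$ of $\o_M$. In particular $-b\leq S-\bar S\leq a$. For a test function $\xi$, \eqref{almostext} gives
$$\int S\,\partial_{\bar k}\big(h^{i\bar k}\partial_{\bar l}\xi\big)\o_e^n=\lim_j\int g_j\,\partial_{\bar k}\big(h_j^{i\bar k}\partial_{\bar l}\xi\big)\o_e^n=\lim_j\int\xi\,\partial_{\bar l}\big(h_j^{i\bar k}\partial_{\bar k}g_j\big)\o_e^n=0 .$$
So the distributional vector field $\nabla^{1,0}S$ is holomorphic. Thus $\bar\partial S$ is as regular as the metric, and elliptic bootstrapping shows that $\o_M$ is smooth and extremal. If $I=0$, then $\|R_{u_j}\|_{L^2}\to0$, and so $S=\bar S$.

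For (iii), by contractivity we may assume $c_0=0$. Let $\mathfrak s(t)$ be the slope of $\Kc$ at $c_t$. Convexity gives $\Kc(w)\geq\Kc(c_t)-\mathfrak s(t)d_2(c_t,w)$ for all $w$, so $\mathfrak s(t)\geq I'=I$. By \cite{may}, the speed of the flow is $\mathfrak s(t)$, and $\Kc(c_\tau)=-\int_0^\tau\mathfrak s^2dt$. Hence
$$\mathcal G_\tau(c_\tau)\leq-\frac12\int_0^\tau\mathfrak s^2dt\leq-\frac12I^2\tau .$$
On the other hand, \eqref{lower} gives $\inf_{\mathcal E^2}\mathcal G_\tau\geq-\frac12I^2\tau-o(\tau)$. Evaluate $\mathcal G_{\tau_j}$ at the midpoint of $u_j$ and $c_{\tau_j}$. The convexity of $\Kc$, the CAT(0) inequality and \eqref{almostmin} give $d_2(u_j,c_{\tau_j})^2/(8\tau_j)=o(\tau_j)$.
\end{proof}

Finally, suppose that a smooth Calabi flow $t\to c_t$ exists on $[0,\infty)$ and that its scalar curvature is bounded in $L^p$. Since $\frac{d}{dt}\Ca(c_t)=-2V^{-1}\|DS\|_{L^2}^2$, there are times $t_j\to\infty$ at which \eqref{almostext} holds with $g_j=S_{\o_{c_{t_j}}}$. Theorem \ref{thmB} applies to the metrics $\o_{c_{t_j}}$, and the argument for (ii) shows that all their pieces are smooth and extremal.

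\end{document}
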